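\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\GL}{GL}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\EE{\mathcal{E}}
\def\FF{\mathcal{F}}
\def\GG{\mathcal{G}}
\def\XX{\mathcal{X}}
\def\eps{\varepsilon}

\begin{document}

\title[Zero coordinates of eigenvectors]{Zero coordinates of eigenvectors of random sign matrices and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

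\begin{abstract}
No-gaps delocalization bounds of Luh and O'Rourke imply that, for a class of non-Hermitian random matrices, an eigenvector with a zero coordinate is exponentially unlikely. We find the exact asymptotics of this probability for an $n\times n$ matrix of independent uniform signs: it is $(\frac32+o(1))n^22^{-n}$, and it comes from eigenvectors with only two nonzero coordinates. We also show that an eigenspace of fixed dimension $k\ge2$ occurs with probability $2^{-kn+o(n)}$. As an application, we obtain the asymptotic probability that a random linear system is uncontrollable. The error terms are smaller than $2^{-n}$, the limit of what anti-concentration for one row can give. To pass this limit we use an entropy estimate for a random matrix written in a random basis over a finite field.
\end{abstract}

\maketitle

\section{Introduction}

The law of an $n\times n$ matrix with independent standard complex Gaussian entries is unitarily invariant, so each of its eigenvectors points in a uniformly random direction. Almost surely, none of the $n^2$ eigenvector coordinates is zero and every eigenspace is a line. Both properties can fail when the entries are discrete. This paper determines how often they fail in the basic discrete model.

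\begin{definition}
A \emph{sign matrix} is a random matrix whose entries are independent and uniform on $\{-1,1\}$. A \emph{sign vector} is an element of $\{-1,1\}^n$.
\end{definition}

There is one evident way for a coordinate to vanish. If two columns are equal or opposite away from their $2\times2$ diagonal block, then $e_i+e_j$ or $e_i-e_j$ may be an eigenvector.

\begin{proposition}[Eigenvectors with two nonzero coordinates]\label{prop:two}
Let $A$ be an $n\times n$ sign matrix, $n\ge3$, and let $S\subset[n]$. The probability that $A$ has an eigenvector supported on at most two indices, all in $S$, is
\[
\tfrac32|S|(|S|-1)2^{-n}+O(n^44^{-n}).
\]
\end{proposition}

Upper bounds come from \emph{no-gaps delocalization}, the principle that no set of coordinates of an eigenvector carries too little mass. Rudelson and Vershynin \cite{RV} established it for large sets, and Lytova and Tikhomirov \cite{LT} found the optimal bounds for sets of at least polylogarithmic size. Luh and O'Rourke reached single coordinates.

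\begin{theorem}[Corollary 2.3, \cite{LO}]\label{thm:LO}
Suppose the real and imaginary parts of the entries of an $n\times n$ matrix are independent and uniformly subgaussian, with mean zero and variance one. There are $C,c,c'>0$ such that for $t\ge e^{-c'n}$, with probability at least $1-Ct$, all eigenvectors $v$ satisfy
\[
\min_i|v_i|\ge c\sqrt t\,n^{-5/2}(\log n)^{-2}\|v\|_2 .
\]
\end{theorem}

They deduce that a zero coordinate, or an eigenspace of dimension two, has probability $O(e^{-c'n})$. For real entries, \cite{LO} has a similar bound for the real eigenvectors. The later paper \cite{LO2} studies the arithmetic structure of eigenvectors and their role in controllability. These arguments do not identify the exponential rate.

The corresponding question for the single eigenvalue $0$ is the singularity problem. Kahn, Koml\'os and Szemer\'edi \cite{KKS} proved that a sign matrix is singular with exponentially small probability, and Tikhomirov \cite{Tik} found the rate $2^{-n+o(n)}$. Jain, Sah and Sawhney \cite{JSS} extended this to every fixed corank. The conjectured asymptotics were obtained very recently.

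\begin{theorem}[Corollary 1.2, \cite{HSW}]\label{thm:HSW}
An $n\times n$ sign matrix is singular with probability $(2+o(1))n^22^{-n}$.
\end{theorem}

For symmetric sign matrices, the rate $2^{-n+o(n)}$ is proved in \cite{OAI}.

We prove the analogue of Theorem \ref{thm:HSW} for eigenvectors. Two difficulties are new. First, the eigenvalue is unknown, and is typically an algebraic number of large degree. Second, anti-concentration for one row cannot give the answer. A bound valid for all values of a linear form in $n-1$ signs is at least $2^{-(n-1)}$. Summed over $n-1$ eigenvectors of a minor and $n$ coordinates, even this bound exceeds the main term of Proposition \ref{prop:two}. We have to show that, for most minors, \emph{no} choice of the remaining row produces a zero.

\section{Main results}\label{sec:main}

Eigenvalues and eigenvectors are complex unless another field is specified.

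\subsection{Results for eigenvectors}

Our first result says that, well beyond the scale $2^{-n}$, an eigenvector either has no zeros or is of the kind counted in Proposition \ref{prop:two}.

\begin{theorem}\label{thm:main}
Let $A$ be an $n\times n$ sign matrix with $n$ sufficiently large. With probability at least $1-2^{-n}\exp(-n^{1/60})$, every eigenvector of $A$ has either exactly $n$ or exactly $2$ nonzero coordinates.
\end{theorem}

\begin{corollary}\label{cor:zero}
An $n\times n$ sign matrix has an eigenvector with a zero coordinate with probability
\[
\tfrac32n(n-1)2^{-n}+O\big(2^{-n}\exp(-n^{1/60})\big).
\]
\end{corollary}

\subsection{Results for eigenspaces}

\begin{theorem}\label{thm:mult}
Fix $k\ge2$. An $n\times n$ sign matrix has an eigenspace of dimension at least $k$ with probability $2^{-kn+o(n)}$.
\end{theorem}

Vu \cite{Vu} conjectured that a symmetric sign matrix has an eigenspace of dimension at least two with probability $(4+o(1))^{-n}$. The case $k=2$ of Theorem \ref{thm:mult} is the same statement for independent entries.

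\subsection{Controllability}

A pair $(A,b)$ is \emph{controllable} if $b,Ab,\dots,A^{n-1}b$ are linearly independent. Controllability with high probability is known for random graphs \cite{OT} and for non-Hermitian models \cite{LO2}. We obtain the asymptotic probability of failure.

\begin{corollary}\label{cor:control}
Let $A$ be an $n\times n$ sign matrix and $b$ a deterministic vector. Up to an error $O(2^{-n}\exp(-n^{1/60}))$, the probability that $(A,b)$ is not controllable is $\frac34n(n-1)2^{-n}$ if $b$ is a sign vector, and $\frac32(n-1)(n-2)2^{-n}$ if $b$ is a standard basis vector.
\end{corollary}

\begin{remark}
Our results concern exact zeros and geometric multiplicities. They do not improve the small ball bound in Theorem \ref{thm:LO}, do not control Jordan blocks, and leave Vu's symmetric conjecture open. We expect the true error in Theorem \ref{thm:main} to be $(3/8+o(1))^n$.
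\end{remark}

\subsection{Outline of the paper}

Section \ref{sec:outline} reduces the problem to three estimates. Two of them are proved in Section \ref{sec:rows} and the third in Section \ref{sec:none}. Section \ref{sec:proof} assembles the main results, and Appendix \ref{sec:app} proves Proposition \ref{prop:two}.

\subsection{Notation}

We write $[n]=\{1,\dots,n\}$ and $e_i$ for the standard basis vectors. Logarithms are natural, and all dimensions tending to infinity are assumed large. For a rectangular matrix, $M-\lambda$ has entries $M_{ij}-\lambda\delta_{ij}$. The \emph{degree} of an eigenvalue is its degree over $\Q$.

Over any field, orthogonality refers to the bilinear form $x\cdot v=\sum x_iv_i$. For a subspace $V\subset\F^N$, let $\supp V$ be the union of the supports of its vectors. With $x$ a uniform sign vector, put
\[
\rho(V)=\max_{w\in\F^N}\P(x+w\perp V).
\]
We write $H$ for Shannon entropy and $I$ for mutual information.

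\section{Outline of the argument}\label{sec:outline}

\subsection{Reduction to a minor}

Let $N=n-1$. Write $B$ for the upper left $N\times N$ block of $A$, and $y$ for the first $N$ entries of the last row. Then $A$ has an eigenvector with last coordinate zero exactly when $B$ has an eigenvector orthogonal to $y$. We treat eigenvalues of bounded and of large degree separately.

\subsection{Three estimates}

There are only polynomially many possible eigenvalues of bounded degree, so for them a union bound suffices.

\begin{theorem}[A fixed eigenvalue]\label{thm:fixed}
The following hold uniformly in $\lambda\in\C$.
\begin{itemize}
\item[(i)] For fixed $k\ge1$ and an $N\times N$ sign matrix $M$,
\[
\P(\dim\ker(M-\lambda)\ge k)\le2^{-kN+o(N)}.
\]
\item[(ii)] For an absolute constant $c>0$ and an $(N+1)\times N$ sign matrix $M$,
\[
\P(|\supp\ker(M-\lambda)|\ge3)\le2^{-N}e^{-cN}.
\]
\end{itemize}
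\end{theorem}

If $\lambda$ has degree $d$, a rational vector orthogonal to its eigenspace is also orthogonal to $d-1$ conjugate eigenspaces. These spare dimensions give anti-concentration that is optimal up to a polynomial factor.

\begin{theorem}[Structure of eigenspaces]\label{thm:structure}
For every $K>0$ there are $d_1,C$ such that the following holds for an $N\times N$ sign matrix with probability at least $1-e^{-KN}$. Every eigenspace $V$ whose eigenvalue has degree at least $d_1$ satisfies $\rho(V)\le N^C2^{-N}$.
\end{theorem}

The third estimate supplies the gain beyond $2^{-N}$.

\begin{theorem}[No orthogonal sign vector]\label{thm:none}
With probability $1-O(N^3\exp(-N^{1/50}))$, no eigenvector of an $N\times N$ sign matrix is orthogonal to any sign vector.
\end{theorem}

The conclusion of Theorem \ref{thm:none} holds whenever the characteristic polynomial is irreducible. Eberhard \cite{Eb} proved that this happens with high probability under the extended Riemann hypothesis. Our proof is unconditional and does not establish irreducibility.

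We exclude degrees up to $N^{0.95}$ by counting invariant subspaces modulo a prime. For larger degrees, suppose the bad event is not rare. Then a bad matrix can be altered in a small corner so that it stays bad for the same sign vector. The altered matrix imposes $N^{0.95}$ linear equations on one coordinate functional, written in a random basis modulo a prime. An entropy argument shows that there is room for only $O(N^{0.9})$ such equations.

\section{Proofs of Theorems \ref{thm:fixed} and \ref{thm:structure}}\label{sec:rows}

\subsection{Preliminaries}

All fields have characteristic different from $2$. We use two classical bounds. Suppose a vector has independent coordinates with atoms at most $\beta$. By Odlyzko's bound \cite{Od}, it lies in a given affine subspace of codimension $j$ with probability at most $\beta^j$. In particular, an affine subspace of dimension $j$ contains at most $2^j$ sign vectors.

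Erd\H os's theorem \cite{Er}, applied to the real part of a generic vector of $V\subset\C^N$, gives
\begin{equation}\label{eq:erdos}
\rho(V)\le\binom{s}{\lfloor s/2\rfloor}2^{-s}\le s^{-1/2},\qquad s=|\supp V|\ge1.
\end{equation}
The only deep result that we use is the following.

\begin{theorem}[\cite{Tik} for $k=1$; Theorem 1.1, \cite{JSS}]\label{thm:JSS}
For fixed $k\ge1$, an $N\times N$ sign matrix has corank at least $k$ with probability $2^{-kN+o(N)}$.
\end{theorem}

In \cite{JSS} this is stated for uniform $0/1$ entries. Normalizing and eliminating the first row and column of a sign matrix leaves $-2$ times such a matrix of order $N-1$, so the two forms are equivalent.

\subsubsection{Exposing rows}

Let $z_N$ be the probability that an $N\times N$ sign matrix has an eigenvector with last coordinate zero. For a matrix $F$ with rows $F_i$, put
\[
\rho_F(V)=\max_i\P(x+F_i\perp V)\le\rho(V).
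\]

\begin{lemma}\label{lem:rows}
Let $M$ be an $m\times N$ sign matrix over $\F$. Fix a subspace $Z\subset\F^N$ of dimension $D$, and let $1\le k\le D$.
\begin{itemize}
\item[(a)] Let $F$ be deterministic, $V=\ker(M+F)$, and $D-k\le m$. Then
\[
\P(V\subset Z,\ \dim V\ge k,\ \rho_F(V)\le\rho)\le\binom m{D-k}\rho^{m-D+k}.
\]
\item[(b)] Let $m=N$ and let $\F$ be algebraically closed. The probability that $M$ has an eigenspace $V\subset Z$ of dimension $k$ with $\rho(V)\le\rho$ is at most
\[
N\binom N{D-k+1}\rho^{N-D+k-1}.
\]
If $\F=\C$, $D=N$ and $k\ge2$, this bound may be multiplied by $z_N$.
\item[(c)] Let $m=N$ and $\F=\F_p$. The probability that $M$ has a cyclic invariant subspace $V\subset Z$ with $\rho(V)\le\rho$ is at most $p^D\rho^{N-D}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Some $D-k$ rows of $M+F$ have common kernel $V$ in $Z$. Fix their indices and condition on them. This determines $V$, and each remaining row is orthogonal to $V$ with probability at most $\rho$.

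(b) As functionals on $Z$, the rows of $M-t$ have rank $D$ over $\F(t)$, and rank $D-k$ at the eigenvalue $t=\lambda$. Take $D-k$ rows that are independent at $\lambda$, and add one row so that the resulting set $J$ is independent over $\F(t)$. Then $\lambda$ is a root of a nonzero minor of these rows. Given the rows in $J$, there are thus at most $N$ choices for $\lambda$, and each determines $V$. Now argue as in (a).

In the last case, the rows in $J\ne[N]$ are dependent at some $\lambda$. This event is determined by those rows. It gives an eigenvector of $M^T$ vanishing outside $J$, so it has probability at most $z_N$.

(c) Fix $J$ such that the coordinate projection $Z\to\F_p^J$ is bijective. For $v\in V$, the vector $Mv\in Z$ is determined by $v$ and the rows in $J$. So those rows and a generator of $V$, which has at most $p^D$ values, determine $V$ and $M|_V$. The restriction of every other row to $V$ is then prescribed.
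\end{proof}

\subsubsection{Sampling}

The next lemma is an abstract form of the sampling argument in \cite{KKS,TV}.

\begin{lemma}\label{lem:sample}
Let $\EE$ be an event depending on $M$, on which a subspace $V=V(M)$ has been chosen. Let $X$ be a tuple of random vectors independent of $M$. Let $\XX$ be a set of values of $X$, each assigned a subspace $Z(X)$. Suppose
\begin{align*}
\P_X(X\in\XX,\ V\subset Z(X))&\ge a\quad\text{for every }M\in\EE,\\
\P_M(\EE,\ V\subset Z(X))&\le b\quad\text{for every }X\in\XX.
\end{align*}
Then $\P(\EE)\le(b/a)\P(X\in\XX)$.
\end{lemma}

\begin{proof}
Compute the probability of $\EE\cap\{X\in\XX,\ V\subset Z(X)\}$ in both orders.
\end{proof}

We will bound $a$ by conditioning the vectors to lie in one coset of $V^\perp$, and $b$ by Lemma \ref{lem:rows}. Beforehand, we split $\EE$ into \emph{levels}, on which $\rho(V)$ or $\rho_F(V)$ is fixed within a factor $2$ or $1+1/N$. These quantities lie in $[2^{-N},1]$, so there are $O(N)$ or $O(N^2)$ levels, respectively.

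\subsubsection{Lazy vectors}

For an integer $k\ge2$, let $\alpha=1/(8k^2)$. A \emph{lazy vector} $z$ has independent coordinates, equal to $0$ with probability $1-\alpha$ and otherwise uniform signs. Put
\[
\rho_\alpha(V)=\P(z\perp V),\qquad\kappa(k,s)=\frac{1+(k-1)e^{-s/(8k^2)}}k .
\]
Note that $\kappa(k,s)<1$ for $s\ge1$. The following comparison uses the level set method of Hal\'asz, as in \cite{KKS,TV}.

\begin{lemma}\label{lem:lazy}
Let $s\ge1$ and $\kappa=\kappa(k,s)$.
\begin{itemize}
\item[(a)] Suppose $V\subset\F_p^N$ has dimension $d$ and its nonzero vectors have at least $s$ nonzero coordinates. Then for some $Y\ge0$,
\[
\rho_\alpha(V)\ge p^{-d}(1+Y),\qquad\rho(V)\le p^{-d}\big(1+\min\{\kappa Y,Y^{k^2}\}\big).
\]
\item[(b)] If $V\subset\C^N$ and $|\supp V|\ge s$, then $\rho(V)\le\kappa\rho_\alpha(V)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For $\xi\in V$ put $\|\xi\|^2=\sum_i\sin^2(\pi\xi_i/p)$. Then $\|\cdot\|$ is subadditive. Define
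\[
W=\sum_{\xi\ne0}e^{-\|\xi\|^2/2},\qquad Y=\sum_{\xi\ne0}e^{-\|\xi\|^2/(2k^2)} .
\]
Use Fourier inversion, the substitution $\xi\mapsto2\xi$, and $|\cos\theta|\le e^{-\sin^2\theta/2}$. This gives $\rho(V)\le p^{-d}(1+W)$. Similarly, $1-2\alpha\sin^2\theta\ge e^{-4\alpha\sin^2\theta}$ gives $\rho_\alpha(V)\ge p^{-d}(1+Y)$. Clearly $W\le Y^{k^2}$.

Let $T(u)=\{\xi\in V:\|\xi\|^2\le u\}$ and $\nu(u)=|T(u)|-1$. The $k$-fold sumset of $T(u)$ contains $0$ and lies in $T(k^2u)$. The average of $\|\xi\|^2$ over a line is at least $s/2$. So if $k^2u<s/2$, the sumset contains no line and has trivial stabilizer. Kneser's theorem \cite{TVbook} then shows that it has at least $k|T(u)|-(k-1)$ elements. Hence $\nu(k^2u)\ge k\nu(u)$.

We have $W=\int_0^\infty\nu(2u)e^{-u}\,du$ and $Y=\int_0^\infty\nu(2k^2u)e^{-u}\,du$. Split the first integral as $W_1+W_2$ at $u_0=s/(4k^2)$. Then $kW_1+W_2\le Y$, while
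\[
W_2=\sum_{\xi\ne0}e^{-\max\{u_0,\|\xi\|^2/2\}}\le e^{-u_0/2}Y .
\]
Therefore $W\le\kappa Y$.

(b) The image of $\Z^N$ in the dual of $V$ is a free abelian group. For large $p$, map it to $\F_p$ so that no nonzero image of a vector in $\{0,\pm1,\pm2\}^N$ goes to zero. This defines a line in $\F_p^N$ with the same support, the same $\rho$ and the same $\rho_\alpha$ as $V$. By (a), $\rho(V)\le1/p+\kappa\rho_\alpha(V)$. Let $p\to\infty$.
\end{proof}

\subsection{Kernels with large support}

The next proposition is essentially from \cite{KKS}. We need it with a shift.

\begin{proposition}\label{prop:KKS}
For every $K>0$ there are $s_0,d_0,\delta>0$ with the following property. Let $M$ be an $m\times N$ sign matrix with $N\le m$ and $m$ large. Let $F\in\C^{m\times N}$ be deterministic and $V=\ker(M+F)$. Then
\[
\P(|\supp V|\ge s_0,\ \rho(V)\ge e^{-\delta m})\le e^{-Km}.
\]
If $m-N\ge d_0$, then $\P(|\supp V|\ge s_0)\le2e^{-Km}$.
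\end{proposition}

\begin{proof}
Let $\sigma>0$ be small in terms of $K$. Choose $k$, and then $s_0$, so that $\kappa(k,s_0)\le\sigma$ and $s_0^{-1/2}\le\sigma$. Put $\delta=\alpha/4$. By \eqref{eq:erdos}, it suffices to consider levels $\rho/2<\rho(V)\le\rho\le\sigma$.

Let $X$ consist of $r=\max\{0,N-\lceil m/2\rceil\}$ independent lazy vectors. Let $\XX$ be the set of linearly independent tuples, and $Z(X)$ the space orthogonal to $X$. Conditioned to be orthogonal to $V$, the vectors are dependent with probability at most $m(1-\alpha)^{m/2}e^{\delta m}\le1/2$. By Lemmas \ref{lem:lazy}(b) and \ref{lem:rows}(a), we may take
\[
a=\tfrac12(\rho/2\sigma)^r,\qquad b=2^m\rho^{m-N+r}.
\]
So the level has probability at most $2^{m+1}(2\sigma)^{m-N+r}\le2^{m+1}(2\sigma)^{\lfloor m/2\rfloor}$. This proves the first claim.

For the second, Lemma \ref{lem:rows}(a) with $Z=\C^N$ bounds the probability that $V\ne0$ and $\rho(V)<e^{-\delta m}$ by $2^me^{-\delta m(m-N)}$.
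\end{proof}

\subsection{Proof of Theorem \ref{thm:structure}}

Take $s_0,d_0$ from Proposition \ref{prop:KKS} with $K+4$ in place of $K$. Put $d_1=d_0+2$ and $C=s_0+2$.

Suppose an eigenspace $V$ violates the conclusion. Let $\mathcal A$ be the set of sign vectors in a most likely coset of $V^\perp$, so $|\mathcal A|>N^C$. Differences of points of $\mathcal A$ are rational. They are therefore orthogonal to the eigenspaces of all conjugates of the eigenvalue, and $\mathcal A$ has affine dimension at most $N-d_1$.

Draw $x_0,x_1,\dots$ independently and uniformly from $\mathcal A$. The probability that one of the first $N$ points lies in the affine span of $s_0$ others is at most $N^{s_0+1}2^{s_0}/|\mathcal A|\le1/2$. Consider the first affine dependence in the sequence. For some $r\le N-d_1$, with probability at least $1/(2N)$, both of the following hold:
\begin{itemize}
\item $x_0,\dots,x_r$ are affinely independent;
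\item $\sum_{j\le r+1}c_jx_j=0$ for a vector $(c_j)$ with at least $s_0$ nonzero coordinates.
\end{itemize}

Fix $r$ and a level $\rho/2<\rho(V)\le\rho$. Let $X=(x_0,\dots,x_{r+1})$ now consist of independent uniform sign vectors. Let $\XX$ be defined by the two properties, and let $Z(X)$ be the space orthogonal to $x_1-x_0,\dots,x_r-x_0$. Since $N-(r+2)\ge d_0$, Proposition \ref{prop:KKS} gives $\P(X\in\XX)\le2e^{-(K+4)N}$. We may take
\[
a=(\rho/2)^{r+2}/(2N),\qquad b=N^22^N\rho^r,
\]
the latter by Lemma \ref{lem:rows}(b) summed over $k$. As $\rho\ge2^{-N}$, we have $b/a\le2N^316^N$. Apply Lemma \ref{lem:sample} and sum over $r$ and the levels. \qed

\medskip
We record a consequence. For $k\ge2$, let $q_N(k)$ be the probability of an eigenspace of dimension at least $k$ whose eigenvalue has degree at least $d_1$. Theorem \ref{thm:structure} and Lemma \ref{lem:rows}(b), summed over the dimension, give
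\begin{equation}\label{eq:q}
q_N(k)\le e^{-KN}+2Nz_N\big(N^{C+1}2^{-N}\big)^{k-1}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:fixed}}

We first extend Theorem \ref{thm:JSS} slightly.

\begin{lemma}\label{lem:shift}
For fixed $k$, the upper bound in Theorem \ref{thm:JSS} remains valid, uniformly, if a deterministic complex vector is added to one row or one column.
\end{lemma}

\begin{proof}
We may assume the last row is shifted. Let $V$ be the kernel of the other rows, and $\rho_0(V)=\P(x\perp V)\ge2^{-N}$. Fix $\eps>0$, and let $\EE$ be the event $\rho(V)>2^{\eps N}\rho_0(V)$.

The shifted matrix has corank at least $k$ only if $\dim V>k$, or if $\dim V=k$ and its last row is orthogonal to $V$. So the probability in question is at most
\[
\P(\EE)+\P(\dim V>k)+2^{\eps N}\E\big[\rho_0(V)\mathbf 1_{\dim V=k}\big]\le\P(\EE)+2^{\eps N}\P(\corank M\ge k),
\]
where $M$ is the unshifted matrix.

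To bound $\P(\EE)$, fix a level $\rho/2<\rho(V)\le\rho$ and an integer $r\ge(k+2)/\eps$. A most likely coset of $V^\perp$ has at least $2^{\eps N}$ sign vectors. Hence $r+1$ samples from it are affinely independent with probability at least $1/2$. Apply Lemma \ref{lem:sample} to such tuples, with $Z$ orthogonal to their differences. We may take $a=\frac12(\rho/2)^{r+1}$ and, by Lemma \ref{lem:rows}(a), $b=N^r(2^{-\eps N}\rho)^r$. Thus $\P(\EE)\le2^{N-\eps rN+o(N)}\le2^{-kN}$. Since $\eps$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Let $M$ have $N+j$ rows, where $j\in\{0,1\}$. Write $M-\lambda=M+F$ and $V=\ker(M+F)$. We claim that, uniformly in $\lambda$ and $\rho_*\le1$,
\begin{equation}\label{eq:fixed}
\P(\dim V\ge k,\ \rho_F(V)\le\rho_*)\le\rho_*^j\,2^{-kN+o(N)}.
\end{equation}
Fix $\eps\in(0,1)$ and a level $\rho/(1+1/N)<\rho_F(V)\le\rho\le\rho_*$. If $\rho\le2^{-(1-\eps)N}$, then Lemma \ref{lem:rows}(a) with $Z=\C^N$ gives the bound $N^{O(1)}\rho^j2^{-k(1-\eps)N}$.

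Otherwise, fix an index $i$ attaining the maximum in $\rho_F(V)$. Sample independent vectors $x+F_i$ conditioned to be orthogonal to $V$. For some $r\le N-k$, the first linear dependence occurs at step $r+1$ with probability at least $1/N$. Fix $r$ as well. These two choices cost a polynomial factor.

Let $k_2=\lceil(k+2)/\eps\rceil$. Put $k_1=k$ if $N-r\le k_2$, and $k_1=k_2$ otherwise. In both cases $r+k_1\le N$. Let $X$ consist of $r+k_1$ unconditioned copies of $x+F_i$. Let $\XX$ require that the first $r$ be linearly independent and the others lie in their span, and let $Z(X)$ be the space orthogonal to $X$.

The vector $F_i$ has at most one nonzero coordinate. Padding $X$ to a square matrix and applying Lemma \ref{lem:shift} gives $\P(X\in\XX)\le2^{-k_1N+o(N)}$. By Jensen's inequality and Lemma \ref{lem:rows}(a), we may take
\[
a=e^{-1}N^{-k_1}\rho^{r+k_1},\qquad b=\binom{N+j}{N-r-k}\rho^{r+j+k}.
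\]
If $N-r\le k_2$, the binomial coefficient is polynomial in $N$, and Lemma \ref{lem:sample} gives $\rho^j2^{-kN+o(N)}$. Otherwise it gives at most
\[
\rho^j2^{N+o(N)}(2^N\rho)^{-k_2}\le\rho^j2^{N-\eps k_2N+o(N)}\le\rho^j2^{-kN}.
\]
This proves \eqref{eq:fixed}, and (i) is the case $j=0$.

For (ii), take $s_0,\delta$ from Proposition \ref{prop:KKS} with $K=1$. By \eqref{eq:fixed}, the event that $V\ne0$ and $\rho(V)<e^{-\delta(N+1)}$ has probability at most $e^{-\delta N}2^{-N+o(N)}$. The event that $\rho(V)$ is larger and $|\supp V|\ge s_0$ has probability at most $e^{-N}$.

Finally, suppose $J=\supp V$ has $3\le|J|<s_0$. Every row with index outside $J$, restricted to $J$, lies in the set of sign patterns orthogonal to $V$. By \eqref{eq:erdos}, this set has density at most $3/8$. A union bound over $J$ and the set gives $O(N^{s_0}(3/8)^N)$.
\end{proof}

\section{Proof of Theorem \ref{thm:none}}\label{sec:none}

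\subsection{Eigenvalues of small degree}

Counting invariant subspaces modulo a prime is related to the method of \cite{Eb}. Our saving comes from the fact that a rational invariant subspace has small trace.

\begin{proposition}\label{prop:small}
An $N\times N$ sign matrix $B$ has an eigenvalue of degree at most $N^{0.95}$ with probability $O(N^3\exp(-N^{1/50}))$.
\end{proposition}

\begin{proof}
Let $f$ be the minimal polynomial of such an eigenvalue and $d=\deg f$. By Cramer's rule, $\ker f(B)$ contains a nonzero integer vector $u$ with entries at most $\exp(N^{O(1)})$. The vectors $u,Bu,\dots,B^{d-1}u$ are independent. They stay independent modulo all but $N^{O(1)}$ primes, since a nonzero minor has at most that many prime divisors.

Put $P=\exp(N^{1/50})$. For at least half of the primes $p\in[P,2P]$, the matrix $B$ thus has a cyclic invariant subspace $V\subset\F_p^N$ of dimension $1\le d\le N^{0.95}$ with the following property. The trace of $B|_V$ is the residue of an integer in $[-N^2,N^2]$, namely the sum of the roots of $f$. By averaging, it suffices to bound the probability of this event for each such $p$.

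First suppose $\rho(V)\le(1+1/N)p^{-d}$. There are at most $4p^{d(N-d)}$ choices for $V$ and $(2N^2+1)p^{d^2-1}$ for $B|_V$. Each occurs with probability at most $\rho(V)^N\le ep^{-dN}$. Summing over $d$ gives $O(N^3/p)$.

Now suppose $\rho(V)>(1+1/N)p^{-d}$. Apply Lemma \ref{lem:lazy}(a) with $k=20$ and $s=1$. Then $Y>N^{-1/400}$, so for an absolute $c>0$,
\[
\rho_\alpha(V)\ge(1+cN^{-1/400})\rho(V).
\]
Fix a level $\rho/(1+1/N)<\rho(V)\le\rho$. Let $D=\lceil C_1N^{0.97}\rceil$, where $C_1$ is a large constant, and let $X$ consist of $N-D$ lazy vectors. Conditioned to be orthogonal to $V$, they are dependent with probability at most $N(1-\alpha)^Dp^d\le1/2$. Lemma \ref{lem:sample} applies to the linearly independent tuples, with
\[
a=(2e)^{-1}\big((1+cN^{-1/400})\rho\big)^{N-D},\qquad b=p^D\rho^{N-D},
\]
the latter by Lemma \ref{lem:rows}(c). Since $D\log p=O(N^{0.99})$, this case has probability at most $\exp(-N^{0.99})$.
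\end{proof}

\subsection{Entropy in a random basis}

Let $\GG$ be a set of $N\times N$ matrices with entries $\pm1$. Assume that it is invariant under simultaneous permutations of rows and columns, and that
\begin{equation}\label{eq:dense}
|\GG|\ge2^{N^2}\exp(-N^{0.3}).
\end{equation}
For the rest of this section, $B$ is uniform on $\GG$, and $B_m$ is its upper left $m\times m$ block. Let $p$ be a prime such that $L=\log p$ lies in $[N^{0.2},2N^{0.2}]$, and let $R=\lfloor N^{0.7}\rfloor$.

For $N/2\le m\le N$, let $g$ be uniform in $\GL_m(\F_p)$ and independent of everything else. For $x=(x',x'')\in\F_p^m\times\F_p^m$, define
\[
\langle x\rangle=(gx',\,x''^{\,T}g^{-1}),\qquad u_i=\langle(e_i,e_i)\rangle,\qquad\Sigma_r=(gB_mg^{-1},u_1,\dots,u_r).
\]
For a permutation matrix $\Pi$, the map $(B_m,g)\mapsto(\Pi B_m\Pi^{-1},g\Pi^{-1})$ preserves the joint law, fixes $\Sigma_0$ and permutes the $u_i$. So the $u_i$ are exchangeable given $\Sigma_0$. Put
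\[
h(m,r)=H(u_{r+1}\mid\Sigma_r),\qquad\gamma(m,r)=2mL-h(m,r).
\]
Then $\gamma(m,r)$ is nonnegative and nondecreasing in $r$.

\begin{proposition}\label{prop:entropy}
For $r\le R/2$ we have $\gamma(N,r)=O(N^{0.9}L)$.
\end{proposition}

We compare $u_{r+1}$ with $\langle x\rangle$, where $x$ is an independent uniform pair of sign vectors. Let $h^*(m,r)=H(\langle x\rangle\mid\Sigma_r)$. The first step shows that $h^*$ exceeds $h$ unless $h$ is nearly maximal. It uses the entropy form of Ruzsa's triangle inequality (see \cite{Tao}) and an averaging over $r$ known as pinning (see \cite{Mo}).

\begin{lemma}\label{lem:growth}
For each $m$ there are $\eta_r\ge0$ with $\sum_{r<R}\eta_r=O(NL^2)$ such that, for $0\le r<R$,
\[
h^*(m,r)-h(m,r)\ge\frac{\gamma(m,r)}{5L}-O(\eta_r+N/L).
\]
\end{lemma}

\begin{proof}
Let $\ell=\lfloor\log_2p\rfloor$. Take independent uniform pairs of sign vectors $x^1,\dots,x^\ell$, and put $O_l=\langle x^l\rangle$. Let $\Xi$ be the collection of all $x^l$ and $O_l$, so $H(\Xi)=O(NL^2)$. Define
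\[
\eta_r=3h(m,r)-H(u_{r+1},u_{r+2},u_{r+3}\mid\Sigma_r,\Xi)\ge0 .
\]
By the chain rule,
\[
\eta_r=2h(m,r)-h(m,r+1)-h(m,r+2)+H(\Xi\mid\Sigma_r)-H(\Xi\mid\Sigma_{r+3}).
\]
This telescopes to $\sum_{r<R}\eta_r=O(NL^2)$.

Fix $r$ and drop it from the notation. All entropies below are conditional on $\Sigma_r$. For $j=1,2,3$, let $U_j^l$ be the contribution of coordinate $r+j$ to $O_l$. It is obtained by multiplying the two components of $u_{r+j}$ by independent signs. We use two facts.

First, let $S,T$ be functions of $\Xi$ and two of $u_{r+1},u_{r+2},u_{r+3}$. Let $U$ be a nonzero scalar multiple of $U_j^l$, where $j$ is the third index. Then $H(U\mid S,T)\ge h-\eta$. The pair $(S+U,T-U)$ determines $S+T$, so its entropy is at least $H(S+T)+H(U\mid S,T)$. Hence
\begin{equation}\label{eq:ruzsa}
H(S+T)\le H(S+U)+H(T-U)-(h-\eta).
\end{equation}

Second, let $J\subset\{1,2,3\}$ be nonempty. Flipping signs shows that $O_l-2\sum_{j\in J}U_j^l$ has the same conditional law as $O_l$. Therefore $h^*\ge H(\sum_{j\in J}U_j^l\mid O_l)$, and in particular $h^*\ge h-\eta$. Also
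\[
I(U_1^l,U_2^l,U_3^l;O_l)\le(3h+6\log2)-(3h-\eta)\le\eta+5 .
\]
With $\beta=h^*-h+2\eta+5\ge0$, it follows that
\begin{equation}\label{eq:short}
H\Big(\sum_{j\in J}U_j^l\Big)\le h^*+\eta+5=(h-\eta)+\beta .
\end{equation}

The conditional law of $(\pm U_1^{l_1},\pm U_2^{l_2},\pm U_3^{l_3})$ does not depend on the signs or the superscripts. Omitting superscripts, \eqref{eq:ruzsa} and \eqref{eq:short} give
\[
H(2U_1+U_2)\le H(U_1+U_2+U_3)+H(U_1-U_3)-(h-\eta)\le(h-\eta)+2\beta .
\]
A second application of \eqref{eq:ruzsa} gives
\[
H(O_{l+1}+4U_1^l)\le H(O_{l+1}-2U_2^{l+1})+H(4U_1^l+2U_2^{l+1})-(h-\eta)\le h^*+2\beta .
\]

Put $S_1=O_1$ and $S_{l+1}=2S_l+O_{l+1}$. Flipping signs shows that $S_l-2U_1^l$ has the same conditional law as $S_l$. A third application of \eqref{eq:ruzsa} gives
\[
H(S_{l+1})\le H(2S_l-4U_1^l)+H(O_{l+1}+4U_1^l)-(h-\eta)\le H(S_l)+3\beta .
\]
Thus $H(S_\ell)\le h+3\ell\beta\le h+5L\beta$.

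On the other hand, the $2^\ell$ sums $\sum_{l<\ell}\pm2^l$ are distinct modulo $p$. Given $g$, the variable $S_\ell$ therefore determines all the $x^l$. So $H(S_\ell)\ge2m\ell\log2\ge2mL-2m$. We conclude that $5L\beta\ge\gamma(m,r)-2m$, which is the claim.
\end{proof}

The second step uses the fact that the next column and row of $B$ are nearly a uniform pair of sign vectors. Define
\[
\Gamma(m,r)=(m^2+2mr)L-H(\Sigma_r),\qquad\theta_m=(2m+1)\log2-H(B_{m+1}\mid B_m).
\]
Both are nonnegative, and $\Gamma(m,r+1)-\Gamma(m,r)=\gamma(m,r)$. By \eqref{eq:dense} and the chain rule, $\sum_m\theta_m\le N^{0.3}$.

\begin{lemma}\label{lem:step}
For $N/2\le m<N$ and $0\le r<R$,
\[
\Gamma(m+1,r+1)\le\Gamma(m,r+1)-\big(h^*(m,r)-h(m,r)\big)+O\big(RL+NL\sqrt{\theta_m}\big).
\]
\end{lemma}

\begin{proof}
Let $\bar x$ consist of the first $m$ entries of column $m+1$ and of row $m+1$ of $B$. By Pinsker's inequality, $\bar x$ can be coupled with a uniform pair $x$, independent of $(B_m,g)$, so that they differ with probability at most $\sqrt{\theta_m}$. Fano's inequality then gives
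\[
H(\langle\bar x\rangle\mid\Sigma_r)\ge h^*(m,r)-2mL\sqrt{\theta_m}-\log2 .
\]

Let $\Sigma'$ be the analogue of $\Sigma_{r+1}$ in dimension $m+1$. By exchangeability, we may form it with the indices $1,\dots,r,m+1$. Write a uniform element of $\GL_{m+1}(\F_p)$ as $\tau\operatorname{diag}(g,1)$, where $\tau$ is a uniform coset representative independent of $g$. The subgroup $\GL_m(\F_p)$ is the stabilizer of $(e_{m+1},e_{m+1}^T)$, so $u_{m+1}$ determines $\tau$. Undoing $\tau$ reveals $\Sigma_r$ and $\langle\bar x\rangle$. There are $p^m(p^{m+1}-1)$ cosets, so
\[
H(\Sigma')\ge(2m+1)L-1+H(\Sigma_r)+H(\langle\bar x\rangle\mid\Sigma_r).
\]
Substitute this in the definition of $\Gamma$, and use $H(\Sigma_{r+1})=H(\Sigma_r)+h(m,r)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:entropy}]
We first bound $\Gamma(m,0)$. Let $k_*$ be the largest dimension of an eigenspace of $B_m$ over $\overline{\F}_p$. Apply Lemma \ref{lem:rows}(b) with $\rho=2^{-k}$. For an unconditioned sign matrix, it shows that $k_*\ge N^{0.6}$ has probability at most $\exp(-N^{1.1})$. By \eqref{eq:dense}, $\E k_*=O(N^{0.6})$.

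The centralizer of $B_m$ has dimension at most $mk_*$. Given $B_m$, the matrix $\Sigma_0$ is uniform on its conjugacy class. Hence
\[
\Gamma(m,0)\le mL\,\E k_*+O(1)=O(N^{1.6}L).
\]

Put $\bar\Gamma(m)=R^{-1}\sum_{r=1}^R\Gamma(m,r)$. Then
\[
\sum_{r<R}\gamma(m,r)=\Gamma(m,R)-\Gamma(m,0)\ge\bar\Gamma(m)-O(N^{1.6}L).
\]
Combine Lemmas \ref{lem:growth} and \ref{lem:step} and average over $r<R$. Each of $N^{1.6}/R$, $NL^2/R$, $N/L$ and $RL$ is $O(N^{0.9})$, so
\[
\bar\Gamma(m+1)\le\Big(1-\frac1{5RL}\Big)\bar\Gamma(m)+O\big(N^{0.9}+NL\sqrt{\theta_m}\big).
\]
Iterate from $m=\lceil N/2\rceil$, where $\bar\Gamma\le3N^2L$. Since $RL=O(N^{0.9})$, the initial value contributes $o(1)$. By the Cauchy--Schwarz inequality,
\[
\bar\Gamma(N)=O\big(RLN^{0.9}+NL(RLN^{0.3})^{1/2}\big)=O(RLN^{0.9}).
\]
Finally, $\Gamma(N,s)\ge(s-r)\gamma(N,r)$ for $s\ge r$, by monotonicity. So $\bar\Gamma(N)\ge R\gamma(N,r)/8$ for $r\le R/2$.
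\end{proof}

\subsection{Eigenvalues of large degree}

Now let $\GG$ be the set of $N\times N$ matrices with entries $\pm1$ such that
\begin{itemize}
\item[(i)] every eigenvalue has degree greater than $N^{0.95}$;
\item[(ii)] every eigenspace is a line;
\item[(iii)] some eigenvector is orthogonal to some sign vector.
\end{itemize}

\begin{proposition}\label{prop:large}
For large $N$, we have $|\GG|<2^{N^2}\exp(-N^{0.3})$.
\end{proposition}

We use the following form of Fano's inequality. Let $\xi$ take values in a finite set $\Omega$. Let $S\subset\Omega$ be determined by $\FF$ and satisfy $|S|\le e^{-\omega}|\Omega|$. Then
\begin{equation}\label{eq:fano}
H(\xi\mid\FF)\le\log|\Omega|-\omega\,\P(\xi\in S)+\log2 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:large}]
Suppose \eqref{eq:dense} holds. Given $B$, choose $y$ uniformly among the sign vectors in (iii). The law of $(B,y)$ is invariant under permutations of $[N]$.

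\emph{Step 1: resampling a corner.} Let $r=\lceil N^{0.55}\rceil$. Let $\FF$ consist of $y$ and the entries of $B$ outside the corner $[r]\times[r]$. By \eqref{eq:dense} and $H(y)\le N\log2$, the corner has entropy at least $r^2\log2-N$ given $\FF$. Subadditivity and symmetry show that its last column $\xi\in\{-1,1\}^r$ satisfies
\begin{equation}\label{eq:column}
H(\xi\mid\FF)\ge r\log2-N^{0.45}.
\end{equation}

Let $B'$ be a conditionally independent copy of $B$ given $\FF$. Put $E=B'-B$ and $\zeta=Ee_r$. The pair $(B',y)$ has the same law as $(B,y)$. In a fixed enumeration of monic irreducible integer polynomials, let $f$ be the first with a root $\lambda$ whose $B'$-eigenvector is orthogonal to $y$. Let $d=\deg f>N^{0.95}$. Consider the rational subspaces
\[
W_1=\ker f(B'^T),\qquad W_2=\operatorname{span}\{(B'^T)^jy:j\ge0\}.
\]
Both are nonzero and invariant under $B'^T$. By (i), both have dimension greater than $N^{0.95}$.

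We claim that, with probability $1-o(1)$, $\zeta$ is orthogonal to neither. On $W_i$ there are more than $N^{0.95}$ linearly independent coordinate functionals. By Chebyshev's inequality, a uniform $r$-element set of indices contains at least $N^{1/2}/2$ of them with probability $1-o(1)$. The law of $W_i$ is permutation invariant. So with probability $1-o(1)$, its projection to the first $r$ coordinates has dimension at least $N^{1/2}/2$.

In that case, $\zeta\perp W_i$ confines $\xi$ to a set of density at most $2^{-N^{1/2}/2}$ that is determined by $(\FF,B')$. Since $H(\xi\mid\FF,B')=H(\xi\mid\FF)$, the bounds \eqref{eq:fano} and \eqref{eq:column} show that this has probability $O(N^{-0.05})$. The claim follows.

\emph{Step 2: two polynomial conditions.} Work on the event of the claim, and put
\[
a(t)=\adj(t-B')\zeta\in\Z[t]^N,\qquad\psi(t)=y\cdot a(t).
\]
Since $\zeta\not\perp W_2$, expanding $(t-B')^{-1}$ at infinity shows that $\psi\ne0$.

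By (ii), $\adj(\lambda-B')=v\tilde v^{\,T}$, where $v,\tilde v\in\Q(\lambda)^N$ are right and left eigenvectors. As $y\cdot v=0$, the polynomial $f$ divides $\psi$. The Galois conjugates of $\tilde v$ span $W_1\otimes\C$, so $\tilde v\cdot\zeta\ne0$. Thus $a(\lambda)$ is an eigenvector. The $\Q$-span of its coordinates is nonzero and closed under multiplication by $\lambda$, so it equals $\Q(\lambda)$. In other words, the linear map
\begin{equation}\label{eq:map}
w\longmapsto w\cdot a(t)\bmod f
\end{equation}
has rank $d$ over $\Q$.

The coefficients of $\psi$ and the minors of \eqref{eq:map} are integers of size $\exp(N^{O(1)})$. So both conclusions survive reduction modulo all but $N^{O(1)}$ primes. By averaging, we can fix a prime $p$ with $L=\log p\in[N^{0.2},2N^{0.2}]$ for which the following holds with probability $1-o(1)$. Modulo $p$, the polynomial $\psi$ is nonzero and divisible by $f$, and \eqref{eq:map} has rank $d$.

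\emph{Step 3: loss of entropy.} Use the notation of Proposition \ref{prop:entropy} with $m=N$. Put $\hat y=y^Tg^{-1}$ and $w=e_r^Tg^{-1}$. Let
\[
T=B'-\zeta e_r^T=B+\sum_{i\le r,\ j<r}E_{ij}e_ie_j^T .
\]
The data $\mathcal D=(\Sigma_{r-1},ge_r,\hat y,E)$ determine $\hat T=gTg^{-1}$ and $\hat\zeta=g\zeta$. For every row vector $w'$,
\[
\det(t-T-\zeta w')=\det(t-T)-w'\adj(t-T)\zeta .
\]
Applying this identity also with $B'$ in place of $T$ shows that $\adj(t-T)\zeta=a(t)$. Hence $\mathcal D$ determines, modulo $p$, both $ga(t)=\adj(t-\hat T)\hat\zeta$ and $\psi(t)=\hat y\,ga(t)$.

On the event in Step 2, the reduction of $f$ is therefore one of at most $2^N$ monic divisors of a known nonzero polynomial. Since $f$ divides $\det(t-B')$, we also have
\[
w\,ga(t)\equiv\det(t-\hat T)\pmod{(p,f)}.
\]
This is an affine system for $w$ of rank $d>N^{0.95}$. So with probability $1-o(1)$, $w$ lies in a set determined by $\mathcal D$ of size at most $2^Np^{N-N^{0.95}}$. By \eqref{eq:fano},
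\[
H(w\mid\mathcal D)\le NL-(1-o(1))N^{0.95}L .
\]
Moreover, $H(ge_r)\le NL$ and $H(E)\le r^2\log3=O(N^{0.9}L)$. Thus
\[
H(u_r\mid\Sigma_{r-1},\hat y)\le2NL-\tfrac12N^{0.95}L .
\]

The $u_i$ remain exchangeable given $(\Sigma_0,\hat y)$, so the same bound holds with any larger index in place of $r$. Sum it over $r\le s\le R/2$. Removing the conditioning on $\hat y$ increases the sum by at most $H(\hat y)\le NL$. Hence the average of $\gamma(N,s-1)$ over this range is at least $\frac12N^{0.95}L-O(NL/R)$. This contradicts Proposition \ref{prop:entropy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:none}]
By Proposition \ref{prop:small}, a sign matrix violates (i) with probability $O(N^3\exp(-N^{1/50}))$. By \eqref{eq:q} with $K=1$ and $z_N\le1$, it satisfies (i) but not (ii) with exponentially small probability. Proposition \ref{prop:large} handles the remaining case.
\end{proof}

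\section{Proof of main results}\label{sec:proof}

An eigenvalue of an $n\times n$ sign matrix is an algebraic integer whose conjugates have modulus at most $n$. For fixed $d_1$, there are only $n^{O(1)}$ such numbers of degree less than $d_1$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
No eigenvector has just one nonzero coordinate. By symmetry and a union bound, it suffices to show that the following event has probability at most $n^{O(1)}2^{-n}\exp(-n^{1/50})$: some eigenvector $v$ has $v_n=0$ and at least three nonzero coordinates. Let $\lambda$ be its eigenvalue. Let $N,B,y$ be as in Section \ref{sec:outline}, and take $d_1,C$ from Theorem \ref{thm:structure} with $K=1$.

Suppose $\lambda$ has degree less than $d_1$. Apply Theorem \ref{thm:fixed}(ii) to the first $N$ columns of $A$ and sum over $\lambda$. This case has probability at most $n^{O(1)}2^{-N}e^{-cN}$.

Suppose $\lambda$ has degree at least $d_1$ and $\dim\ker(B-\lambda)\ge2$. Theorem \ref{thm:none}, applied in dimension $N-1$, gives $z_N=O(N^3\exp(-N^{1/50}))$. By \eqref{eq:q}, this case has probability at most
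\[
q_N(2)\le e^{-N}+N^{O(1)}2^{-N}\exp(-N^{1/50}).
\]

In the remaining case, $\lambda$ has degree at least $d_1$, and $\ker(B-\lambda)$ is a line orthogonal to $y$. Discard the exceptional event of Theorem \ref{thm:structure} and condition on $B$. The conditional probability is at most $N^{C+1}2^{-N}$, and it is zero unless $B$ lies in the exceptional event of Theorem \ref{thm:none}. So this case has probability at most $e^{-N}+O(N^{C+4}2^{-N}\exp(-N^{1/50}))$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:zero} and \ref{cor:control}]
Corollary \ref{cor:zero} follows from Theorem \ref{thm:main} and Proposition \ref{prop:two} with $S=[n]$. Taking $S=[n-1]$ instead gives
\begin{equation}\label{eq:z}
z_n=\tfrac32(n-1)(n-2)2^{-n}+O\big(2^{-n}\exp(-n^{1/60})\big).
\end{equation}

The pair $(A,b)$ is uncontrollable exactly when the orthogonal complement of $\operatorname{span}\{A^jb\}$ is nonzero. This complement is $A^T$-invariant, so the condition is that $A^T$ has an eigenvector orthogonal to $b$. For $b=e_i$, the probability is $z_n$.

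Conjugation by a diagonal matrix of signs preserves the law of $A$. So the probability is the same for all sign vectors $b$, and equals the probability for a uniformly random one. By the reduction in Section \ref{sec:outline}, that probability is $z_{n+1}$. Now use \eqref{eq:z}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
The first $k+1$ columns are equal with probability $2^{-kn}$, which gives the lower bound. For the upper bound, take $d_1$ from Theorem \ref{thm:structure} with $K=k$. By Theorem \ref{thm:fixed}(i) and a union bound, eigenvalues of degree less than $d_1$ contribute at most $2^{-kn+o(n)}$. By \eqref{eq:q} and \eqref{eq:z}, the others contribute at most $e^{-kn}+n^{O(1)}2^{-kn}$.
\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:two}}\label{sec:app}

Suppose an eigenvector is supported in $\{i,j\}$. Any third row shows that it is a multiple of $e_i+\sigma e_j$ with $\sigma=\pm1$. There are $|S|(|S|-1)$ such lines with $i,j\in S$.

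The vector $e_i+\sigma e_j$ is an eigenvector exactly when
\[
a_{li}+\sigma a_{lj}=0\quad\text{for all }l\notin\{i,j\},\qquad a_{ii}+\sigma a_{ij}=a_{jj}+\sigma a_{ji}.
\]
These two conditions are independent and have probabilities $2^{-(n-2)}$ and $3/8$. Their product is $\frac32 2^{-n}$.

If two distinct such lines consist of eigenvectors, then at least $n-4$ rows are orthogonal to both. By Odlyzko's bound, this has probability at most $4^{-(n-4)}$. The Bonferroni inequalities complete the proof. \qed

\end{document}
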